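# The pointwise rate of isotonic least squares in several dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the exponent of the pointwise error of the least squares estimator of a coordinatewise monotone function on $[0,1]^d$, under uniform random design and Gaussian noise. Where the function is $C^2$ with positive partial derivatives, the rate is $n^{-\gamma_d+o(1)}$, with $\gamma_d=\min\{(d+1)/(6d),\,1/d\}$. For every $d\ge3$ this is polynomially faster than the local minimax rate $n^{-1/(d+2)}$ attained by block estimators. For $d\geq 3$ we also identify the leading bias as an anisotropic mean curvature of the level surface, and show that the rate drops to $n^{-1/(2d)+o(1)}$ at a Lipschitz corner.

## 1. Introduction

Let
$$Y_i=f(X_i)+\sigma\varepsilon_i,\qquad i=1,\dots,n,$$
where the $X_i$ are uniform on $[0,1]^d$, the $\varepsilon_i$ are standard normal, all these variables are independent, and $\sigma>0$. The function $f:[0,1]^d\to\mathbb R$ is nondecreasing for the coordinatewise order. The least squares estimator (LSE) $\hat f_n$ is any nondecreasing function minimizing $\sum_i(Y_i-\hat f_n(X_i))^2$. Its values at the design points are unique.

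### Previous results

For $d=1$ the pointwise theory of monotone estimation is classical, and the rate is $n^{-1/3}$ (Prakasa Rao [17], Brunk [5]). Anevski and Fougères [1] showed that the same rate results when monotonicity is imposed by rearranging a kernel estimator instead of by projection.

For $d\ge2$ the theory of the LSE has mainly been global. Its worst-case root mean squared error over bounded monotone functions is $n^{-1/(2d)}$ up to logarithms (Chatterjee, Guntuboyina and Sen [6]; Han, Wang, Chatterjee and Samworth [13]).

Sharp local results concern a different procedure, the max–min block estimator [11, 9]. Han and Zhang [14] found its limit law. At a point with positive partial derivatives its rate is $n^{-1/(d+2)}$, which they proved to be locally asymptotically minimax. The LSE optimizes over all upper sets, a class too large for the noise process to be tight, and they remark that "it is hard to expect a limiting distribution theory for the LSE".

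Two other works bear on the question. Bagchi and Dhar [3] state a limit theorem based on a multivariate convex minorant, which is not used here. The recent preprint [19], of which I have seen only excerpts, derives sup-norm rates for least squares estimators from local perturbations. Our preliminary bound $n^{-1/(2d)+o(1)}$ (Lemma 3) is an argument of that kind, and I claim no novelty for it.

### Results

Let $O\subset(0,1)^d$ be an open set on which $f$ is $C^2$ and every $\partial_if$ is positive. Define
$$\mathcal R_n(x)^2=\mathbb E\big[(\hat f_n(X_1)-f(X_1))^2\mid X_1=x\big],\qquad \gamma_d=\min\Big\{\frac{d+1}{6d},\frac1d\Big\}.$$
For $d\ge3$, Section 3 defines a constant $c_d\in(0,\infty)$. Put $\Phi(p)=c_d(p_1\cdots p_d)^{1/d}$ and
$$\mathcal Mf=-\operatorname{div}\nabla\Phi(\nabla f)=\frac{\Phi(\nabla f)}{d}\Big(\sum_i\frac{\partial_{ii}f}{(\partial_if)^2}-\frac1d\sum_{i,j}\frac{\partial_{ij}f}{\partial_if\,\partial_jf}\Big).$$
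This is an anisotropic mean curvature of the level surfaces of $f$.

**Theorem 1 (rate).** *Let $d\ge2$.*

*(a) For every compact $\mathcal K\subset O$ and all $\delta,k>0$,*
$$\mathbb P\Big(\sup_{\mathcal K}|\hat f_n-f|>n^{-\gamma_d+\delta}\Big)=O(n^{-k}),\qquad \sup_{\mathcal K}\mathcal R_n\le n^{-\gamma_d+o(1)}.$$

*(b) The exponent is exact. We have $\mathcal R_n(x)=n^{-\gamma_d+o(1)}$ at every $x\in O$ if $d\le4$, and at every $x\in O$ with $\mathcal Mf(x)\ne0$ if $d\ge5$. In every dimension, $(\int_B\mathcal R_n^2)^{1/2}=n^{-\gamma_d+o(1)}$ for every closed ball $B\subset O$.*

**Theorem 2 (bias).** *For $d\ge3$ and $x\in O$,*
$$n^{1/d}\big(\mathbb E[\hat f_n(X_1)\mid X_1=x]-f(x)\big)\longrightarrow\sigma\,\mathcal Mf(x).$$

**Theorem 3 (corners).** *Let $d\ge3$, $x_0\in(0,1)^d$ and $f(x)=\sum_ix_i+\frac12|x-x_0|$. Then $\mathcal R_n(x_0)=n^{-1/(2d)+o(1)}$.*

The exponents compare as follows.

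| $d$ | 3 | 4 | 5 | 6 |
|---|---|---|---|---|
| LSE, global worst case [13] | 1/6 | 1/8 | 1/10 | 1/12 |
| Block estimator, pointwise [14] | 1/5 | 1/6 | 1/7 | 1/8 |
| **LSE, pointwise (Theorem 1)** | **2/9** | **5/24** | **1/5** | **1/6** |

The formula also gives $\gamma_1=1/3$ and $\gamma_2=1/4$. From $d=3$ on, the way in which monotonicity is imposed changes the exponent, and $n^{1/(d+2)}(\hat f_n(x)-f(x))\to0$ in probability on $O$. This does not contradict [14]: the LSE is superefficient at smooth functions and polynomially suboptimal at some Lipschitz ones. Theorem 3 also shows that upper and lower bounds on the partial derivatives alone cannot give an exponent above $1/(2d)$.

We do not remove the factors $n^{o(1)}$ or obtain a limit law. The proofs use the random design and do not cover lattices.

### Method

Measure lengths in units of $n^{-1/d}$ and let $\ell\asymp n^{1/(2d)}$. Heuristically, overfitting at unit scale gives the level surfaces of $\hat f_n$ a surface tension, which makes them rigid over distances of order $\ell$. If they fluctuate by $h$, the estimator averages over slabs of volume $\ell^{d-1}h$. This gives $h=\ell^2(\ell^{d-1}h)^{-1/2}$, subject to $h\ge1$. Thus $h=\ell^{\xi_*}$, where
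$$\xi_*=\max\{0,(5-d)/3\},\qquad \gamma_d=(2-\xi_*)/(2d).$$

This is the roughness exponent predicted by Grinstein–Ma and Villain for random-field interfaces. Dembin, Elboim and Peled [8] proved it for a model with a quadratic elastic energy. Here there is no elastic term, and the tension must be derived from the noise and the order constraint.

We define the tension by superadditivity, as in [7], and compute its form from the volume-preserving symmetry of Hammersley's problem [12]. We then alternate concentration with large-scale regularity, a strategy from quantitative homogenization [2]. The regularity step uses the doubling of variables of Ishii and Lions [15] and a reflection coupling.

## 2. Local fits

Let $\mathbf 1=(1,\dots,1)$, $E=\mathbf 1^\perp$, and let $\Pi$ be the orthogonal projection onto $E$. We write $x=(y,\tau)$, with $y=\Pi x$ and $\tau=\mathbf 1\cdot x$. Then
$$\tau'-\tau\ge d\,|y'-y|\quad\Longrightarrow\quad x'\ge x.\tag{1}$$
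Balls $B(x,r)$ are closed, and cubes and boxes are axis-parallel. A set is *order-convex* if it contains every point lying between two of its points. A function is *regular* if it is Lipschitz with all partial derivatives in $[1/2,2]$.

Let $\mathcal P$ be a unit-rate Poisson process on $\mathbb R^d$ whose points $X$ carry independent standard normal marks $\varepsilon_X$. Let $\mathcal P^z$ be the same process with one more marked point at $z$. We write $N(A)$ for the number of points in $A$, and $\varepsilon(A)$, $g(A)$ for the sums of $\varepsilon_X$, $g(X)$ over these points.

The parameter $\ell$ tends to infinity, and constants do not depend on it. A statement holds *with overwhelming probability* (w.o.p.) if it fails with probability $O(\ell^{-k})$ for every $k$. **Every w.o.p. statement in Sections 2–4 is asserted for $\mathcal P$ and, uniformly in $z$, for $\mathcal P^z$.**

A *squeeze* is a positive diagonal matrix of determinant one. Translations and squeezes preserve the order and the law of $\mathcal P$. Changing the signs of positions, marks and function values exchanges upper and lower bounds, so we often prove only one of the two.

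Let $u$ be nondecreasing on a compact convex set $\Omega$. A set $A\subset\operatorname{int}\Omega$ is *lowerable* if
$$x\in A,\quad x'\in\Omega,\quad x'\le x,\quad u(x')=u(x)\quad\Longrightarrow\quad x'\in A.$$
*Raisable* sets are defined with $x'\ge x$. Given a signal $F$, the *force* is $g=\ell^{-2}(u-F)$. We call $u$ an *$(F,\ell)$-fit on $\Omega$* if
$$\varepsilon(A)\ge g(A)\ \text{ for lowerable }A,\qquad \varepsilon(A)\le g(A)\ \text{ for raisable }A.\tag{2}$$
For a *weak fit*, the first inequality is required only when $u>F$ on $A$, and the second only when $u<F$ on $A$.

If $u$ is nondecreasing on a larger convex set, a set lowerable in $\Omega$ remains lowerable there. Indeed, $u$ is constant on the segment from $x$ to $x'$, so this segment cannot reach $\partial\Omega$. Hence fits and weak fits restrict to smaller convex sets. Moreover, an isotonic LSE for responses $F(X)+\ell^2\varepsilon_X$ is a fit: (2) is the first-order condition for slightly lowering or raising its values on $A$.

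An *upper level set* is a set $\{u\ge t\}$ or $\{u>t\}$. Lower level sets are their complements.

**Lemma 1 (comparison).** *Let $u_1,u_2$ be fits on $\Omega$ for the same marked points, with forces $g_1,g_2$.*

*(i) Let $A$ be the intersection of an upper level set of $u_1$ and a lower level set of $u_2$. If $A\cap\partial\Omega=\emptyset$ and $N(A)>0$, then $g_1(X)\le g_2(X)$ at some point $X\in A$ of the process. The two fits may have different parameters $\ell$.*

*(ii) Suppose the parameters agree, $0\in\Omega$ is a point of the process, $F_1(0)=F_2(0)=0$, and $|u_i-F_i|\le W$. If $S=\{F_1\ge-2W,\ F_2\le2W\}$ avoids $\partial\Omega$, then $u_1(0)-u_2(0)\le\sup_S(F_1-F_2)$.*

*Proof.* In (i), $A$ is lowerable for $u_1$ and raisable for $u_2$, so $g_1(A)\le\varepsilon(A)\le g_2(A)$. For (ii), apply (i) to $A=\{u_1\ge u_1(0),\,u_2\le u_2(0)\}\subset S$. At the resulting point,
$$u_1(0)-u_2(0)\le u_1(X)-u_2(X)\le F_1(X)-F_2(X).\qquad∎$$

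**Lemma 2 (noise).** *For a cube $B$ of side $s\ge2$, let $\Xi(B)$ be the supremum of $|\varepsilon(A)|$ over order-convex $A\subset B$. For every $q\geq1$, $\|\Xi(B)\|_{L^q}\le C_qs^{d-1}$, with an extra factor $\log s$ if $d=2$.*

*Proof.* This is standard chaining. We may assume $s=2^m$. An order-convex set is a difference of nested upper sets, so it suffices to treat upper sets $U$ of $B$.

Let $U_k$ be the union of the half-open dyadic subcubes of side $2^k$ contained in $U$, let $U_{m+1}=\emptyset$, and put $M_k=2^{(m-k)(d-1)}$. There are at most $4^{M_k}$ possible sets $U_k$, since each two-dimensional slice is described by a lattice path. Also, $U_k$ determines $U_{k+1}$. Each diagonal chain of subcubes contains at most one cube meeting both $U$ and its complement, so $|U_k\setminus U_{k+1}|\le CM_k2^{kd}$.

For fixed $A$ and $|\theta|\le1$ we have $\mathbb Ee^{\theta\varepsilon(A)}\le e^{\theta^2|A|}$. Taking $\theta=\pm2^{-kd/2}$ and using a union bound gives
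$$\big\|\max_U|\varepsilon(U_k\setminus U_{k+1})|\big\|_{L^q}\le C_qM_k2^{kd/2}=C_qs^{d-1}2^{k(1-d/2)}.$$
The remainder $U\setminus U_0$ lies in a union of at most $dM_0$ unit cubes, for which there are at most $16^{M_0}$ choices. The same exponential bound, applied to $\sum|\varepsilon_X|$, bounds its contribution by $C_qM_0$. Now sum over $k$. An extra point contributes at most $|\varepsilon_z|$. ∎

By the layer-cake formula, every nondecreasing $h$ on $B$ satisfies
$$\Big|\sum_{X\in B}\varepsilon_Xh(X)\Big|\le3\,\Xi(B)\sup_B|h|.\tag{3}$$
Fix $\delta>0$. Markov's inequality, Poisson tail bounds and a union bound show that w.o.p., for all order-convex sets $A$ and cubes $B$ in $B(0,\ell^4)$,
$$|\varepsilon(A)|\le\ell^\delta(1+\operatorname{diam}A)^{d-1},\qquad N(B)\ge|B|/2\ \text{ if $B$ has side at least }\ell^\delta.\tag{4}$$

**Lemma 3 (first localization).** *On the event (4), the following holds for large $\ell$. Let $F$ be regular on $\Omega=B(x_0,24W)\subset B(0,\ell^4)$, and let $u$ be a weak $(F,\ell)$-fit there with $|u-F|\le W$. Then $|u-F|(x_0)\le\ell^{1+\delta}$.*

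*Proof.* We show that if $W\ge\ell^{1+\delta}$, then $|u-F|\le W/2$ on $B(x_0,12W)$. Iteration gives the lemma.

Suppose $t=u(x_1)>F(x_1)+W/2$ at a point of the smaller ball. The function $F^*=F+|\cdot-x_1|/4$ is nondecreasing. Let $A=\{u\ge t,\ F^*\le t-W/4\}$. On $A$ we have $u-F\ge W/4$ and $|x-x_1|\le4W$. The set $A$ is lowerable and order-convex, and it contains a cube of side $cW$ with lowest corner $x_1$. Hence
$$cW^{d+1}\ell^{-2}\le g(A)\le\varepsilon(A)\le C\ell^\delta W^{d-1},$$
contradicting $W\ge\ell^{1+\delta}$. ∎

## 3. The mean of a fit

### Surface tension

Let $d\ge3$. For $p\in(0,\infty)^d$ and a bounded open box $B$, let $\mathcal W(p,B)$ consist of the functions $w$ that vanish outside $B$ and make $w(x)+p\cdot x$ nondecreasing on $\mathbb R^d$. They are bounded by $C_p\operatorname{diam}B$. Define
$$\Phi(p)=\sup_B\frac1{|B|}\,\mathbb E\sup_{w\in\mathcal W(p,B)}\sum_X\varepsilon_Xw(X).$$

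For large cubes the ratio is bounded, by Lemma 2 and (3). Admissible functions on disjoint boxes can be added, because monotonicity can be checked locally along coordinate lines. Packing a large cube with translates of any given box therefore shows that $\Phi(p)<\infty$. Taking $w$ to be plus or minus a small bump shows that $\Phi(p)>0$.

Clearly $\Phi(tp)=t\Phi(p)$ for $t>0$, and $\Phi(Tp)=\Phi(p)$ for every squeeze $T$. Hence
$$\Phi(p)=c_d(p_1\cdots p_d)^{1/d},\qquad c_d=\Phi(\mathbf 1).$$
Put $a=c_d/d$. At a point where $\nabla F=\mathbf 1$ we have $\mathcal MF=a\operatorname{tr}(\Pi D^2F)$.

### Model fits

Let $d\ge2$, and let $\mathcal Q$ be the set of symmetric matrices $Q$ with $Q\mathbf 1=0$. For $Q\in\mathcal Q$, the noncharacteristic Cauchy problem
$$\prod_i\partial_iG=1,\qquad G(y)=\tfrac12y\cdot Qy\ \text{ on }E,\qquad\nabla G(0)=\mathbf 1\tag{5}$$
has a smooth solution $G=G^Q$ near $0$, by the method of characteristics [10, §3.2]. Differentiating the equation gives $D^2G(0)\mathbf 1=0$, so $D^2G(0)=Q$.

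We use (5) because $T_z=\operatorname{diag}(1/\partial_iG(z))$ is then a squeeze. The recentred function
$$G^z(x)=G(z+T_zx)-G(z)$$
solves the same differential equation, and satisfies $\nabla G^z(0)=\mathbf 1$ and $D^2G^z(0)\mathbf 1=0$.

Fix a closed cube $D$ centred at $0$ such that $G$ is smooth near $2D$, with partial derivatives in $[2/3,3/2]$. Fix $0<\nu\le1/10$ and set
$$H=\ell^{1+\nu},\qquad \ell^{1+10\nu}\le R\le\ell^3,\qquad G_R(x)=RG(x/R).$$
The *model fit* $u$ minimizes $\sum_{X\in RD}(G_R(X)+\ell^2\varepsilon_X-u(X))^2$ over nondecreasing $u$ with $|u-G_R|\le H$. Extend it to $2RD$ by
$$u(x)=\max\Big\{G_R(x)-H,\ \max_{X\in RD,\,X\le x}u(X)\Big\}.$$
The extension is nondecreasing, and $w=u-G_R$ satisfies $|w|\le H$ everywhere.

The model fit is a weak fit on $RD$. By Lemma 3, w.o.p. $|w|<H$ on $RD/2$, and then $u$ is a $(G_R,\ell)$-fit on $RD/2$. Let $b(x)$ be the expectation of $w(x)$ when the model fit is built from $\mathcal P^x$.

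**Lemma 4 (averaged bias).** *Let $\chi$ be smooth and supported in the interior of $D/2$. If $d\ge3$, then*
$$\int\chi(z)\,\frac R{\ell^2}\,b(Rz)\,dz\longrightarrow\int\chi\,\mathcal MG.$$
*If $d=2$, the left side is $O(\log\ell)$.*

*Proof.* For small $|s|$ let $\tilde G=G+s\chi$ and
$$V(s)=\max_w\sum_{X\in RD}\Big(\varepsilon_Xw(X)-\frac{w(X)^2}{2\ell^2}\Big),$$
where $|w|\le H$ and $\tilde G_R+w$ is nondecreasing. At $s=0$ the maximizer is that of the model fit. For $d\ge3$ we first prove
$$R^{-d}\,\mathbb EV(s)\longrightarrow\int_D\Phi(\nabla\tilde G).\tag{6}$$

*Lower bound.* Partition $D$ into small cubes $D_j$. Choose vectors $p_j\le\nabla\tilde G$ on $D_j$ with $\sum|D_j|\Phi(p_j)$ close to the integral. Pack $RD_j$ with translates of a fixed box that nearly attains $\Phi(p_j)$, and add up nearly optimal functions on these translates. The sum is feasible and bounded by a constant. Its quadratic term has mean $O(R^d/\ell^2)$, which gives the lower bound.

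*Upper bound.* Cover $D$ by slightly enlarged small open cubes $B_j\subset2D$. Choose $\eta>0$ and $p_j\ge\nabla\tilde G+\eta\mathbf 1$ on $B_j$, with $\sum|B_j|\Phi(p_j)$ close to the integral. Take smooth $0\le\chi_j\le1$, supported in $B_j$, with $\sum\chi_j=1$ on $D$.

Extend the maximizer $w$ to $2RD$ as above. Since $|w|\le H=o(R)$, the product rule for increments gives $\chi_j(\cdot/R)\,w\in\mathcal W(p_j,RB_j)$ for large $\ell$. Marks outside $RD$ are centred and independent of $w$. Therefore
$$\mathbb EV(s)\le\sum_j\mathbb E\sum_{X\in\mathcal P}\varepsilon_X\chi_j(X/R)w(X)\le R^d\sum_j|B_j|\Phi(p_j).$$
This proves (6).

The function $V$ is concave, because the feasible pairs $(s,w)$ form a convex set. Let $w$ be the maximizer at $s=0$ and let $\chi_R=R\chi(\cdot/R)$. W.o.p. $|w|<H$ on the support of $\chi_R$, and then $w-s\chi_R$ is feasible at $s$ for all sufficiently small $|s|$. On this event, concavity gives for all $s$ under consideration
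$$V(s)\le V(0)+sZ,\qquad Z=\sum_X\chi_R(X)\big(\ell^{-2}w(X)-\varepsilon_X\big).$$
These variables have polynomially bounded second moments, so $\mathbb EV(s)\le\mathbb EV(0)+s\,\mathbb EZ+o(1)$. By Mecke's formula [16, Theorem 4.1], $R^{-d}\mathbb EZ$ is the integral in the statement. Apply (6) and then let $s\to0$ from both sides. This gives
$$R^{-d}\mathbb EZ\to\int\nabla\Phi(\nabla G)\cdot\nabla\chi=\int\chi\,\mathcal MG.$$
For $d=2$, replace (6) by $0\le\mathbb EV(s)\le CR^2\log R$, which follows from (3), and use one fixed $s$ of each sign. ∎

Lemma 4 controls the bias only on average. However, any one good point of a model fit can be moved by a translation and a squeeze so as to touch a given signal. This yields a pointwise statement. Put
$$\rho=(RH)^{1/2}\ell^\nu,\qquad\text{so that}\qquad \rho/R\le\ell^{-3\nu}.$$

**Proposition 5 (pointwise bias).** *Let $\Omega=B(0,\rho)$, and let $F=F_\ell\in C^2(\Omega)$ satisfy $F(0)=0$, $\nabla F(0)=\mathbf 1$ and $|D^2F|\le C/R$. Let $u$ be a random function with $|u(0)|\le H$. Suppose that, outside an event of probability $\pi$, $u$ is an $(F,\ell)$-fit on $\Omega$ for $\mathcal P^0$ with $|u-F|\le H$.*

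*(a) Then $|\mathbb Eu(0)|\le C(H^2/R+\pi H)$.*

*(b) Suppose also that $d\ge3$, that $RD^2F\to M$ uniformly on $\Omega$ for a constant matrix $M$, that $\pi H=o(\ell^2/R)$, and that*
$$\sup_\Omega|RD^2F\,\mathbf 1|=O(\rho/R).\tag{7}$$
*Then $\mathbb Eu(0)=(a\operatorname{tr}\Pi M+o(1))\,\ell^2/R$.*

*Proof.* We prove the upper bounds. For (b), fix $\eta>0$ and take $Q=\Pi M\Pi+3\eta\Pi$. For (a), take $\eta=1$ and let $Q$ be a large multiple of $\Pi$. Let $G=G^Q$.

Apply Lemma 4 with $\chi\ge0$ supported close to $0$. It provides $z=z_\ell\in D/4$ with $|D^2G^z(0)-Q|\le\eta$ and
$$b(Rz)\le(a\operatorname{tr}Q+\eta)\,\ell^2/R.$$
For $d=2$ the bound is $C\ell^2(\log\ell)/R$ instead.

Build the model fit from the image of $\mathcal P^0$ under $x\mapsto Rz+T_zx$. Pull it back and subtract $G_R(Rz)$. The resulting function $u_2$ is within $H$ of $F_2=(G^z)_R$, is w.o.p. an $(F_2,\ell)$-fit on $\Omega$ for $\mathcal P^0$, and has $\mathbb Eu_2(0)=b(Rz)$.

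Let $\omega=\sup_\Omega|RD^2(F_2-F)\mathbf 1|$, which is bounded. Throughout $\Omega$ we have $RD^2(F_2-F)\ge\eta$ as a quadratic form on $E$. Taylor's formula and Young's inequality give
$$R(F_2-F)(x)\ge\eta|y|^2/4-C\omega\tau^2.$$
Suppose both fits are within $W\le H$ of their signals, and let $S=\{F\ge-2W,\ F_2\le2W\}$. Both signals equal $\tau+o(1)|x|$ on $\Omega$, so $|\tau|\le3W+o(1)|y|$ on $S$. Thus on $S$,
$$4RW\ge R(F_2-F)\ge\eta|y|^2/8-C\omega W^2.$$
It follows that $|x|^2=O(RH)=o(\rho^2)$ on $S$. Lemma 1(ii) now gives
$$u(0)\le u_2(0)+C\omega W^2/R.\tag{8}$$
Take $W=H$ and take expectations. This proves (a). Under (7) we have $\omega=O(\rho/R)$, so $\omega H^2=o(\ell^2)$. Letting $\eta\to0$ proves (b). ∎

Apply (b) to a model fit recentred at $x$, with signal $(G^{x/R})_R$ and $M=Q$. For $d\ge3$ this gives
$$b(x)=(a\operatorname{tr}Q+o(1))\,\ell^2/R\qquad\text{uniformly in }|x|\le H.\tag{9}$$

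**Lemma 6 (concentration).** *For the model fit built from $\mathcal P$ or $\mathcal P^z$, every deterministic Borel set $B\subset RD$ with $|B|\ge1$ satisfies*
$$\Big\|g(B)-\ell^{-2}\int_Bb\Big\|_{L^q}\le C_q|B|^{1/2}\qquad(q\ge1).$$

*Proof.* Let $J=\varepsilon(B)-g(B)$. Given the positions, the vector $(g(X))$ is the Euclidean projection of $(\varepsilon_X)$ onto a closed convex set. The residual of such a projection is $1$-Lipschitz, so $|\nabla_\varepsilon J|^2\le N(B)$.

Inserting a point at $x\in RD$ with mark $t_*=\ell^{-2}w(x)\in[-1,1]$ leaves $J$ unchanged. Indeed, the extended fit remains feasible and has zero residual at $x$.

The Poincaré inequality for Poisson processes [16, Theorem 18.7] states that, for square-integrable $\Psi$,
$$\operatorname{Var}\Psi\le\mathbb E\iint\big(\Psi(\mathcal P\cup\{(x,t)\})-\Psi(\mathcal P)\big)^2\,\gamma(dt)\,dx,$$
where $\gamma$ is the standard normal law. Moreover,
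$$\int(\phi(t)-\phi(t_*))^2\,\gamma(dt)\le C\int\phi'^2\,d\gamma\qquad\text{uniformly in }|t_*|\le1,$$
by the Gaussian Poincaré inequality and the Sobolev inequality on $[-1,1]$. Combining these facts with Mecke's formula gives $\operatorname{Var}\Psi\le C\,\mathbb E|\nabla_\varepsilon\Psi|^2$ for every polynomial $\Psi$ in $J$.

Let $m_q=\mathbb E(J-\mathbb EJ)^q$ for even $q$. These moments are finite because $|g|\le1$. We obtain $m_2\le C|B|$ and, by Hölder's inequality,
$$m_{2q}\le m_q^2+Cq^2\,m_{2q}^{1-1/q}\,\|N(B)\|_{L^q}.$$
Induction over powers of two gives $m_q\le C_q|B|^{q/2}$. The same bound holds for $\varepsilon(B)$, and $\mathbb Eg(B)=\ell^{-2}\int_Bb$ by Mecke's formula.

Finally, a point at $z$ can be inserted with its neutral mark $t_*$, which is then moved to $\varepsilon_z$. This changes $J$ by at most $(N(B)+1)^{1/2}(|\varepsilon_z|+1)$, which proves the claim for $\mathcal P^z$. ∎

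## 4. Improving the exponent

In this section $d\ge3$. For $0<\xi<1$, consider the following statement.

> **P($\xi$).** For all $Q\in\mathcal Q$ and $K,\eta>0$, the model fit with $R=\ell^{2-\xi}$ and $\nu=(1-\xi)/10$ satisfies, w.o.p.,
> $$|u-G_R-a(\operatorname{tr}Q)\ell^\xi|\le\eta\ell^\xi\quad\text{on }B(0,K\ell).$$

We shall prove P($\xi$) for every $\xi\in(\xi_*,1)$. The first step uses model fits as barriers. It shows that level surfaces of arbitrary fits approximately solve a Poisson equation.

**Lemma 7 (touching).** *Assume P($\alpha$). For every $\eta\in(0,1)$ there are $K,\beta>0$ such that, for every $\delta>0$, the following holds w.o.p. for all choices of the data below.*

*Let $\ell^\delta\le r\le\ell^2$, $\kappa=r^{\alpha-2}$ and $x_0=(y_0,\tau_0)\in B(0,\ell^2)$. Let $P$ be a quadratic polynomial on $E$ with*
$$P(y_0)=-\tau_0,\qquad|\nabla P(y_0)|\le\beta,\qquad D^2P=\kappa Q,\qquad|Q|\le1,$$
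*and put $\Psi=\tau+P(y)$. Let $U$ be an upper level set of any fit on $\Omega=B(x_0,Kr)$, with force $g$. If $x_0\in\overline U$ and $U\subset\{\Psi\ge0\}$, then some point $X\in U$ of the process satisfies*
$$\Psi(X)\le5r^\alpha,\qquad g(X)\le\kappa(a\operatorname{tr}Q+\eta).$$

*Proof.* Use coordinates centred at $x_0$. Let $\theta=\eta/(1+3ad)$ and $K=5\theta^{-1/2}$. Choose $Q'$ from a fixed finite subset of $\mathcal Q$ so that $2\theta\Pi\le Q'-Q\le3\theta\Pi$.

Write $\nabla\Psi(0)=\mu T\mathbf 1$, where $T$ is a squeeze and $|\mu-1|+|T-I|\le C\beta$. Put $\Gamma(x)=G^{Q'}_{1/\kappa}(Tx)$. Since $\kappa^2r^3=o(r^\alpha)$, Taylor's formula gives
$$\mu\Gamma-\Psi\ge\kappa(\theta|y|^2-C\beta|x|^2)-o(r^\alpha)\quad\text{on }\Omega.\tag{10}$$

Apply P($\alpha$) with $r$ in place of $\ell$, after translating and squeezing the process. It provides a fit $u_2$ on $\Omega$ with
$$|u_2-\Gamma-a(\operatorname{tr}Q')r^\alpha|\le r^\alpha,\qquad g_2\le\kappa(a\operatorname{tr}Q'+\theta).$$
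W.o.p. such fits exist for all $(x_0,T,r,Q')$ simultaneously. To see this, take a union bound over an $\ell^{-10}$-net of $(x_0,T,r)$, using a larger ball and tolerance $\theta/2$. This is allowed because $r\ge\ell^\delta$. Rounding to the net changes $\Gamma$ by $o(1)$ on $\Omega$ and changes $r,\kappa$ by factors $1+o(1)$.

Let $A=U\cap\{u_2\le(a\operatorname{tr}Q'+2)r^\alpha\}$. Then
$$U\cap\{\Gamma\le r^\alpha\}\subset A\subset\{\Gamma\le3r^\alpha\}.$$
In particular $A$ contains the cube $(0,cr^\alpha)^d$, so $N(A)>0$ by (4).

On $A$, (10) first gives $0\le\Psi\le O(r^\alpha)$. Hence $|\tau|\le\beta|y|+o(r)$ and $|x|^2\le2|y|^2+o(r^2)$. If $\beta$ is small enough in terms of $\theta$, (10) then gives
$$0\le\Psi\le5r^\alpha-\kappa\theta|y|^2/2\quad\text{on }A.$$
So $|x|^2\le21r^2/\theta$ on $A$, and $A$ avoids $\partial\Omega$. Lemma 1(i) finishes the proof. ∎

**Proposition 8 (regularity).** *Assume P($\alpha$). Fix $k\ge1$ and a sufficiently small $\delta>0$. Put $L=\ell^{1+2\delta}$ and $\Lambda=\ell^{5\delta}$. W.o.p., every $(F,\ell)$-fit $u$ on $B(0,\ell^{1+3\delta})$ with*
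$$|u-F|\le\ell^{1+\delta},\qquad m:=\sup|F-\tau|\le\ell$$
*has the following properties.*

*(a) $|u-\tau|\le2m+6L^\alpha$ on $B(0,kL)$.*

*(b) If $m\le\ell^\alpha$, then $u(x')\ge u(x)$ for all $x,x'\in B(0,L)$ with*
$$\tau'-\tau>\Lambda^{2/(1-\alpha)}+\Lambda|y'-y|^\alpha.$$

*Proof.* For a level $t=O(L)$ and $|y|=O(L)$, define
$$v(y)=-\inf\{\tau:u(y,\tau)\ge t\}.$$
This is well defined because $|u-\tau|\le2\ell^{1+\delta}=o(L)$. By (1), $v$ is $d$-Lipschitz. If a polynomial $P$ touches $v$ from above at $y_0$, then $U=\{u\ge t\}$ lies locally in $\{\tau+P\ge0\}$, and $(y_0,-P(y_0))\in\overline U$. This is the configuration of Lemma 7.

**(a)** Use Lemma 7 with $\eta=1/2$. Let $M_k=\sup_{B(0,kL)}|u-\tau|$. Take $x_1=(y_1,\tau_1)\in B(0,kL)$ and $t=u(x_1)$, so that $v(y_1)\ge-\tau_1$. For some $k'$ depending only on $k$ and $K$,
$$|v+t|\le M:=\max(M_{k'},L^\alpha)\qquad\text{on }\{|y-y_1|\le(K+2)L\}.$$

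Put $\kappa=M/L^2$. Let $c_1\ge-\tau_1$ be the maximum of $v(y)-\kappa|y-y_1|^2/2$ on this ball. It is attained at some $y_0$ with $|y_0-y_1|\le2L$. Thus $P=c_1+\kappa|y-y_1|^2/2$ touches $v$ from above at $y_0$, with slope at most $2M/L=o(1)$. The scale $r$ defined by $r^{\alpha-2}=\kappa$ lies in $[\ell^{1/2},L]$.

Lemma 7 gives a point $X$ with $u(X)\ge t$, $\tau(X)\le\tau_1+5L^\alpha$ and $g(X)\le C\kappa$. Hence
$$t\le F(X)+C\ell^2\kappa\le\tau_1+5L^\alpha+m+C\ell^{-4\delta}M.$$
Together with the reflected bound, this proves
$$M_k\le m+5L^\alpha+C\ell^{-4\delta}\max(M_{k'},L^\alpha).$$
Iterating $\lceil1/\delta\rceil$ times, and using $|u-\tau|\le2\ell^{1+\delta}$ at the last step, gives (a).

**(b)** Let $x=(y_1,\tau_1)$ and $t=u(x)$. By (a), on any fixed multiple of $B(0,L)$ we have $|v+t|\le8L^\alpha$ and $|g|\le9\ell^{4\delta}L^{\alpha-2}$. For $|y|,|y'|\le10L$ put
$$\Theta(y,y')=v(y)-v(y')-\Lambda^{2/(1-\alpha)}-\Lambda|y-y'|^\alpha-L^{\alpha-2}|y-y_1|^2.$$
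It suffices to prove $\Theta\le0$. Setting $y=y_1$ and using $v(y_1)\ge-\tau_1$ then gives (b).

We claim that, for some fixed $\eta>0$ and all large $\ell$, these bounds together with the conclusion of Lemma 7 and its reflection force $\Theta\le0$. This claim is deterministic. If it fails, there are counterexamples with $\eta_j\to0$ and with $\ell_j$ as large as we wish. Choose them so that $K(\eta_j)$ and $1/\beta(\eta_j)$ are at most $\log\ell_j$.

Let $(\bar y,\bar y')$ be a point of positive maximum of $\Theta$, and write $\bar y-\bar y'=se$ with $s\ge0$ and $|e|=1$. The oscillation and Lipschitz bounds on $v$ give
$$|\bar y-y_1|\le4L,\qquad s=o(L),\qquad s\ge\Lambda^{2/(1-\alpha)}/d.$$
Consequently
$$\Lambda s^{\alpha-1}\le C/\Lambda,\qquad L^{\alpha-2}+\sup|g|=o(\Lambda s^{\alpha-2}).\tag{11}$$
For $z\in E$ with $|z|\le1/4$, define
$$\phi_j(z)=\frac{v(\bar y+sz)-v(\bar y)-2L^{\alpha-2}s(\bar y-y_1)\cdot z}{\Lambda s^\alpha},\qquad\psi_j(z)=\frac{v(\bar y'+sz)-v(\bar y')}{\Lambda s^\alpha}.$$
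Both vanish at $0$. Maximality gives, uniformly in $z,z'$,
$$\phi_j(z)-\psi_j(z')\le|e+z-z'|^\alpha-1+o(1).$$

Pass to a subsequence along which $e$ converges and $-\phi_j$, $\psi_j$ $\Gamma$-converge, to $-\phi$ and $\psi$ respectively. Such a subsequence always exists on a separable metric space. For $\phi$, this means that $\limsup\phi_j(z_j)\le\phi(z)$ whenever $z_j\to z$, with convergence to $\phi(z)$ for some such sequence. The function $\phi$ is upper semicontinuous and bounded above, $\psi$ is lower semicontinuous and bounded below, and
$$\phi(0)=\psi(0)=0,\qquad\phi(z)-\psi(z')\le|e+z-z'|^\alpha-1.\tag{12}$$

We show that $\phi$ is subharmonic in the open ball. Otherwise, by the standard viscosity characterization of subharmonic functions, there is a quadratic $q$ with $\Delta q<0$ such that $\phi-q$ has a finite strict local maximum at an interior point. The maximizers of $\phi_j-q$ on a fixed small ball around that point then converge to it.

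Undoing the scaling produces a quadratic that touches $v$ from above on a ball of radius $cs$, with Hessian $\Lambda s^{\alpha-2}D^2q$. By (11), its slope at the contact point is $O(L^{\alpha-1}+1/\Lambda)$. Put $\kappa=\Lambda s^{\alpha-2}|D^2q|$. The associated scale is $r\asymp s\Lambda^{-1/(2-\alpha)}$, so $r\ge\ell^\delta$ and $K(\eta_j)r=o(s)$. Lemma 7 gives a point with $g(X)\le-c\kappa$, contradicting (11). Thus $\phi$ is subharmonic. By reflection, $\psi$ is superharmonic.

Finally, put $z'=z-2(e\cdot z)e$ in (12) and average over the sphere $|z|=1/8$ in $E$. Both $z$ and $z'$ are uniform on this sphere, so the mean value inequalities give
$$0=\phi(0)-\psi(0)\le\operatorname{avg}\big[(1+2e\cdot z)^\alpha-1\big]<0.$$
The last inequality is strict concavity. This contradiction proves the claim. ∎

Part (b) strengthens the order relation (1). It lets us compare a fitted value with averages over much wider slabs.

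**Proposition 9 (induction).** *Suppose that $\alpha=1$, or that $\alpha<1$ and P($\alpha$) holds. Then P($\xi$) holds whenever*
$$\frac{4\alpha}{3\alpha+d-1}<\xi<\alpha.$$
*Consequently P($\xi$) holds for every $\xi\in(\xi_*,1)$.*

*Proof.* Let $u$ be the model fit in P($\xi$). Fix a small $\delta>0$, and put $h=\ell^{\xi-\delta}$ and $r=\ell^{(\xi-7\delta)/\alpha}$. For $x\in B(0,2K\ell)$ let
$$B^\pm=x+\{|y|\le r,\ h\le\pm\tau\le2h\}.$$

W.o.p., $u\ge u(x)$ on $B^+$ and $u\le u(x)$ on $B^-$. For $\alpha=1$ this is (1). For $\alpha<1$ it follows from Proposition 8(b), since $\Lambda^{2/(1-\alpha)}+\Lambda r^\alpha=o(h)$. The hypotheses of that proposition hold by Lemma 3 and the bound $m\le C\ell^{2+6\delta}/R\le\ell^\alpha$.

Thus $u(x)$ lies between the averages of $u$ over the points of the process in $B^-$ and in $B^+$. Since $r=o(\ell)$, on both sets
$$|G_R-G_R(x)|\le2h+C(r+h)\ell/R=o(\ell^\xi).$$
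Their volume is of order $r^{d-1}h$. The assumed lower bound on $\xi$ is equivalent to $2-\frac\xi2\big(1+\frac{d-1}\alpha\big)<\xi$. So, for small $\delta$, we have $\ell^2|B^\pm|^{-1/2}\le\ell^{\xi-c}$ with $c>0$.

By Lemma 6, (9) and concentration of $N(B^\pm)$, the average of $u-G_R$ over the points in $B^\pm$ is w.o.p.
$$\frac{\ell^2g(B^\pm)}{N(B^\pm)}=(a\operatorname{tr}Q+o(1))\,\ell^\xi.$$
This proves the required estimate at $x$. A union bound over integer points, followed by monotonicity, gives P($\xi$).

For the last assertion, the iterates of $\alpha\mapsto4\alpha/(3\alpha+d-1)$ starting from $1$ decrease to $\xi_*$. The map is continuous, so by induction P($\xi$) holds for every $\xi<1$ that exceeds some iterate. ∎

## 5. Proofs of the theorems

### Rescaling

Fix $x_0\in O$. Put $\mu=(\prod_i\partial_if(x_0))^{1/d}$, $T=\operatorname{diag}(\mu/\partial_if(x_0))$, $R=n^{1/d}$ and $\ell^2=\sigma R/\mu$. Define
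$$F(x)=\frac R\mu\big(f(x_0+Tx/R)-f(x_0)\big),\qquad u(x)=\frac R\mu\big(\hat f_n(x_0+Tx/R)-f(x_0)\big).$$
Then $u$ is an LSE for responses $F(X)+\ell^2\varepsilon_X$ at $n$ uniform points in a box of volume $n$. We have $F(0)=0$ and $\nabla F(0)=\mathbf 1$. On some ball $B(0,3cR)$, the function $F$ is regular and $|D^2F|\le C/R$.

The design is $\mathcal P$ conditioned to have $n$ points in the box, an event of probability of order $n^{-1/2}$. So w.o.p. statements carry over. They also carry over conditionally on $X_1$, by using $\mathcal P^z$. Fitted values at design points lie between the extreme responses, so the exceptional events contribute negligibly to their moments.

We first show that, for every $\delta>0$, w.o.p.
$$|u-F|\le\ell^{1+\delta}\quad\text{on }B(0,cR).\tag{13}$$
Fix $\eta=c/24$, and suppose $u(x)>F(x)+\eta R$ at some $x\in B(0,2cR)$. The subset
$$A=\{u>F(x)+\eta R\}\cap\{F\le F(x)+\eta R/2\}$$
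of the box is order-convex and contains a cube of side comparable to $R$. The fitted values on $A$ can be lowered slightly, so $\varepsilon(A)\ge g(A)\ge c'R^d$. This contradicts (4). By symmetry, $|u-F|\le\eta R$ on $B(0,2cR)$, and Lemma 3 gives (13). This argument used only monotonicity of $F$ on the box and regularity on $B(0,3cR)$.

### Proof of Theorem 1(a)

For $d=2$ we have $\xi_*=1$, and (13) bounds $u(0)$. For $d\ge3$, apply Proposition 8(a) with $\alpha$ close to $\xi_*$ and $m\le C\ell^{2+6\delta}/R\le C\ell^{6\delta}$. In both cases, for every $\delta'>0$, w.o.p.
$$|u(0)|\le\ell^{\xi_*+\delta'}.$$
Since $\ell^{\xi_*}/R\asymp n^{-\gamma_d}$, this is the claimed bound at $x_0$. It is uniform over compact subsets of $O$. A union bound over a grid of mesh $1/n$ and monotonicity give the supremum bound. The same argument conditionally on $X_1$ bounds $\mathcal R_n$. ∎

### Proof of Theorem 2

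Condition on $X_1=x_0$. Take $\nu\le1/20$ and $\Omega=B(0,\rho)$ as in Proposition 5. The total variation distance between $\mathrm{Bin}(k,p)$ and $\mathrm{Poisson}(kp)$ is at most $p$ [4]. We can therefore couple the marked design with $\mathcal P^0$ so that they agree on $\Omega$ outside an event of probability
$$\pi\le C\rho^d/n\le C\ell^{-d(1-3\nu)/2}.\tag{14}$$
For $d\ge3$ this gives $\pi H\to0$. By (13), replacing $u$ by $F$ when $\sup_\Omega|u-F|>H$ changes $\mathbb Eu(0)$ negligibly.

All hypotheses of Proposition 5(b) now hold with $M=\mu^{-1}TD^2f(x_0)T$, except possibly (7). That hypothesis served only to make $\omega W^2=o(\ell^2)$ in (8). We can now obtain this by reducing $W$.

Apply Lemma 3 and Proposition 8(a) to each of the two fits in that proof, around every integer point of $\frac34\Omega$, after subtracting the value of the signal at that point. The gradients of both signals are $\mathbf 1+O(\rho/R)$. Hence $m\le C\ell^{1+3\delta}\rho/R=o(\ell)$ for small $\delta$. By monotonicity, both fits are within a deterministic $W=o(\ell)$ of their signals on $\Omega/2$, outside the coupling failure and a negligible event. The comparison leading to (8) applies on $\Omega/2$, since $|x|=o(\rho)$ on $S$. As $\omega$ is bounded, the conclusion of Proposition 5(b) holds.

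The normalized bias in Theorem 2 equals $\mu\,\mathbb Eu(0)$, and
$$\mu\,\mathbb Eu(0)\longrightarrow\sigma a\operatorname{tr}(\Pi M)=\sigma\,\mathcal Mf(x_0).\qquad∎$$

### Proof of Theorem 1(b) for $d\le4$

We use two standard properties of isotonic regression [18, Chapter 1]. It is a contraction in the sup norm, and each fitted value is the average of the responses that share that fitted value.

Condition on $X_1=x_0$, and write $u_{F'}$ for the LSE when the signal is $F'$. Fix a small $\nu>0$. Let $\zeta:\mathbb R^d\to[0,1]$ be smooth, supported in the unit ball and equal to $1$ near $0$. Put
$$\theta=\ell^{5\nu},\qquad\psi(x)=\theta\,\zeta(x/\ell^{1+3\nu}).$$
The signal $F+\psi$ is nondecreasing, and $|D^2\psi|\le C/R$. Apply Proposition 5(a), with (13) and (14), to $F$ and to $F+\psi-\theta$. This gives
$$\mathbb Eu_F(0)=O(\ell^{4\nu}),\qquad\mathbb Eu_{F+\psi}(0)=\theta+O(\ell^{4\nu}).\tag{15}$$

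Only a thin slab of this perturbation matters. Let
$$S=\{|x|\le\ell^{1+3\nu},\ |F(x)|\le\ell^{\xi_*+6\nu}\},\qquad\text{so that}\qquad|S|\le\ell^{d-1+\xi_*+C\nu}.$$
Consider the signals $F+\psi1_S+s\psi1_{S^c}$, for $0\le s\le1$. Their fitted values differ from those of $u_F$ by at most $\theta$. By the conditional version of Theorem 1(a), the following therefore holds w.o.p. for all $s$: every design point in the support of $\psi$ that shares its fitted value with $0$ lies in $S$.

On this event, the fitted value at $0$ is always an average of responses that do not depend on $s$. It takes finitely many values and is continuous in $s$, so it is constant. With (15), this gives
$$\mathbb Eu_{F+\psi1_S}(0)-\mathbb Eu_F(0)\ge\theta/2.$$

The $\chi^2$-divergence of the data under $F+\psi1_S$ from the data under $F$ is
$$\mathbb E\exp\Big(\ell^{-4}\sum_{X\in S}\psi(X)^2\Big)-1\le\theta^2\ell^{-2\xi_*+C\nu}.$$
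Here we used $d-5=-3\xi_*$, and the fact that the right side tends to zero for small $\nu$. The Cauchy–Schwarz inequality, as in the Hammersley–Chapman–Robbins bound, yields
$$\theta^2/4\le\mathbb E[u_F(0)^2]\;\theta^2\ell^{-2\xi_*+C\nu}.$$
Since $\nu$ is arbitrary, $\mathcal R_n(x_0)\ge n^{-\gamma_d-o(1)}$. Fatou's lemma gives the integrated lower bound. ∎

### Proof of Theorem 1(b) for $d\ge5$

The pointwise assertion follows from Theorem 2. For the integrated one, call $i$ *good* if $X_i$ lies in the ball concentric with $B$ of half the radius, $\varepsilon_i>1$, and no other design point is within $n^{-1/d}$ of $X_i$. The expected number of good indices is at least $cn$.

W.o.p. $\sup_B|\hat f_n-f|\le n^{-1/d+\delta}$. A good index $i$ then has a positive residual, so its fitted value cannot be raised alone. Hence there is $j\ne i$ with $X_j\ge X_i$ and $\hat f_n(X_j)=\hat f_n(X_i)$.

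The estimator is constant on the segment between these two points, while $f$ increases along it at a rate bounded below inside $B$. It follows that $|X_j-X_i|\le Cn^{-1/d+\delta}$ and $f(X_j)-f(X_i)\ge cn^{-1/d}$. At one of the two points, the error is therefore at least $cn^{-1/d}/2$.

Good points are $n^{-1/d}$-separated, so each index belongs to at most $Cn^{d\delta}$ of these pairs. Thus
$$\int_B\mathcal R_n^2=\frac1n\,\mathbb E\sum_{X_i\in B}(\hat f_n-f)^2(X_i)\ge c\,n^{-2/d-d\delta}.$$
Since $\delta$ is arbitrary, this completes the proof. ∎

### Proof of Theorem 3

Condition on $X_1=x_0$ and rescale with $\mu=1$ and $T=I$. Then $F=\tau+|x|/2$ is regular, and (13) gives the upper bound.

For the lower bound, fix $\xi\in(\xi_*,1)$. Let $u_1$ be the model fit of P($\xi$) with $Q=\Pi$, built from the same marked points, and let $F_1$ be its signal. On $\Omega=B(0,20H)$ we have $F-F_1\ge|x|/4$. W.o.p. both $u_1$ and $u$ are fits on $\Omega$, within $H$ of their signals.

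The set $\{F_1\ge-2H,\ F\le2H\}\cap\Omega$ lies in $B(0,16H)$. Lemma 1(ii) and P($\xi$) therefore give, w.o.p.,
$$u(0)\ge u_1(0)\ge a\ell^\xi.$$
Letting $\xi\uparrow1$ gives $\mathcal R_n(x_0)\ge n^{-1/(2d)-o(1)}$. ∎
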